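# Diffusion in the critical almost Mathieu operator and the exact transport exponents of the Fibonacci Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical almost Mathieu operator is diffusive. For every frequency of bounded type, including the golden mean, the phase-averaged mean square displacement lies between $ct$ and $Ct$ for all large $t$. For almost every frequency it is $t^{1+o(1)}$. Equivalently, these laws hold for the Hofstadter model on $\mathbb Z^2$ with no averaging at all. We also prove Piéchon's conjecture, which expresses every phase-averaged transport exponent through the density of states, for this operator and for the Fibonacci Hamiltonian. In the Fibonacci case this determines the growth of every moment at every coupling.

## 1. Introduction

Let $(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+v_\omega(n)\psi(n)$ be an ergodic operator on $\ell^2(\mathbb Z)$, with density of states measure $\nu$ and spectrum $\Sigma=\operatorname{supp}\nu$. We consider two classes.

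* The **critical almost Mathieu operator** has $v_\theta(n)=2\cos2\pi(\theta+n\alpha)$. The frequency $\alpha$ is of *bounded type* if $\operatorname{dist}(k\alpha,\mathbb Z)\ge c_\sigma k^{-\sigma}$ for all $k\ge1$ with $\sigma=1$. It is of *Roth type* if such a bound holds for every $\sigma>1$. Almost every $\alpha$ is of Roth type.
* **Linearly repetitive potentials** range over a subshift on a finite subset of $\mathbb R$ in which every admissible word of length $n$ occurs in every admissible word of length $Cn$. The main example is the Fibonacci Hamiltonian, $v_\theta(n)=\lambda\mathbf 1_{[1-1/\varphi,1)}(\theta+n/\varphi \bmod 1)$, where $\varphi=(1+\sqrt5)/2$.

Write $\mathbb E$ for the average over $\omega$, and $B(x,r)=[x-r,x+r]$. For $p>0$ put
$$M_p(t)=\mathbb E\sum_n(1+|n|^p)\,|\langle\delta_n,e^{-itH_\omega}\delta_0\rangle|^2,\qquad \overline M_p(T)=\frac2T\int_0^\infty e^{-2t/T}M_p(t)\,dt,$$
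$$Z_p(\varepsilon)=\int\nu(B(x,\varepsilon))^{-p}\,d\nu(x).$$
The transport exponents $\beta^\pm(p)$ are the upper and lower limits of $\log\overline M_p(T)/(p\log T)$. The same limits with $Z_p(1/T)$ in place of $\overline M_p(T)$ are the generalized dimensions $D^\pm(1-p)$ of $\nu$.

### Previous results

Numerical work going back to [HA, GKP] indicates that the critical almost Mathieu operator spreads diffusively, or nearly so. Piéchon [Pi] conjectured that $\beta(p)=D(1-p)$ for this operator and for the Fibonacci chain. Mantica [Ma] proposed the same formula for Jacobi matrices of Julia sets; see [BSB] for rigorous results there. Rüdinger and Piéchon [RP] argued that $D(-1)=1/2$ in the almost Mathieu case.

For the critical almost Mathieu operator, Bellissard, Guarneri and Schulz-Baldes [BGS] proved $\beta^\pm(p)\ge D^\pm(1-p)$ for Roth $\alpha$ and $0<p<1$. Quasi-ballistic motion occurs for sufficiently Liouville $\alpha$ [JZ]. Recent work bounds the dimension of the spectrum from above [BJK] and below [QW]. I know of no earlier sub-ballistic upper bound on the transport exponents at critical coupling.

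For the Fibonacci Hamiltonian, Damanik and Tcheremchantsev [DT] proved anomalous transport at large coupling. Damanik, Fillman and Ong [DFO] developed that method for quantum walks. The gap between their upper and lower bounds for the Fibonacci walk prompted this paper. Damanik, Gorodetski and Yessen [DGY] computed the limit $\tilde\alpha_u$ of the exponents as $p\to\infty$. To my knowledge no exponent was known at any finite $p$. Damanik and Gorodetski [DG, §1, Remark (j)] asked whether $\inf_p\beta^-(p)\ge\dim_H\nu$.

### New results

We write $a\asymp b$ if $a/b$ lies between positive constants. Constants may depend on the model and on $p$.

**Theorem 1 (diffusion).** *Consider the critical almost Mathieu operator.*

*(a) If $\alpha$ is of bounded type, then $M_2(t)\asymp t$ for $t\ge1$.*

*(b) If $\alpha$ is of Roth type, then $M_2(t)=t^{1+o(1)}$ as $t\to\infty$.*

There is no time average in Theorem 1. Moreover, $2(M_2(t)-1)$ is exactly the mean square displacement of a particle started at one site of $\mathbb Z^2$ in a uniform magnetic field of flux $2\pi\alpha$ per plaquette (§5).

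**Theorem 2 (Piéchon's formula).** *For every $p>0$,*
$$\overline M_p(T)\asymp Z_p(1/T)\qquad(T\ge1)$$
*holds for the critical almost Mathieu operator with $\alpha$ of bounded type, and for every linearly repetitive potential with uniformly perfect spectrum. For Roth $\alpha$ it holds up to a factor $T^{o(1)}$. In all these cases $\beta^\pm(p)=D^\pm(1-p)$.*

Here *uniformly perfect* means that, for some $c>0$, the set $\Sigma$ meets $\{x:cr\le|x-x_0|\le r\}$ whenever $x_0\in\Sigma$ and $0<r<\operatorname{diam}\Sigma$.

For the Fibonacci Hamiltonian, let $\mathsf T(x,y,z)=(2xy-z,x,y)$ be the trace map on the surface $x^2+y^2+z^2-2xyz=1+\lambda^2/4$. Its bounded orbits form a hyperbolic set. Let $\mathcal P(s)$ be the pressure of $-s\log\|D\mathsf T|_{E^u}\|$ on that set.

**Theorem 3 (Fibonacci exponents).** *For every $\lambda>0$ and $p>0$ we have $\overline M_p(T)\asymp T^{p\beta(p)}$, where $\beta(p)$ is determined by*
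$$\mathcal P\big(p\beta(p)\big)=(1-p)\log\varphi .$$
*The function $\beta$ is real analytic and strictly increasing, with $\beta(0+)=\dim_H\nu$, $\beta(1)=\dim_H\Sigma$ and $\beta(\infty)=\tilde\alpha_u$.*

This answers the question of [DG], with equality. All three theorems concern phase averages of self-adjoint operators. I do not determine exponents at individual phases, treat quantum walks, or claim that $M_2(t)/t$ converges.

### Method

As in [DT, DFO], we study the resolvent at $E+i/T$. We show that its spatial range is $1/\nu(B(E,1/T))$. The upper bound comes from a Wronskian inequality for quasimodes. The principle that eigenvalue clustering limits transport is due to Breuer, Last and Strauss [BLS]. For the almost Mathieu operator, the lower bound combines self-duality, as in [BGS], with the large sieve.

To evaluate $Z_2$ we use the chiral gauge of Becker, Jitomirskaya and Krasovsky [BJK]. We show that the range of the resolvent is comparable to the Poisson integral of a single probability measure. This is a local, irrational-frequency analogue of the Last–Wilkinson sum rule [LW]. The same measure is used in [QW].

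## 2. Quasimodes and decay of the resolvent

For $z=E+i\varepsilon$ with $\varepsilon>0$, put $A=\varepsilon(H_\omega-z)^{-1}$ and
$$m_p(z)=\mathbb E\sum_n(1+|n|)^p|A(n,0)|^2,$$
$$\kappa(z)=m_0(z)=\int\frac{\varepsilon^2\,d\nu(x)}{|x-z|^2},\qquad \mu(z)=\sup_{r\ge\varepsilon}\frac\varepsilon r\,\nu(B(E,r)).$$
Parseval's formula gives
$$\overline M_p(1/\varepsilon)\asymp\frac1\varepsilon\int_{\mathbb R}m_p(E+i\varepsilon)\,dE.\tag{1}$$
For $R\ge1$,
$$\kappa\le\nu(B(E,R\varepsilon))+\int_{R\varepsilon}^\infty\frac{2\varepsilon^2}{r^3}\,\nu(B(E,r))\,dr\le\nu(B(E,R\varepsilon))+\frac{2\mu}R.\tag{2}$$
In particular $\kappa\le3\mu$.

Call $z$ *near* if $\operatorname{dist}(E,\Sigma)\le\varepsilon$. For near $z$ we have $\frac12\le\|A\|^2\le1$ and $c\min(1,\varepsilon)\le\mu\le1$.

**Convention.** In the bounded type and linearly repetitive cases, $\sigma=1$ and $a\lesssim b$ means $a\le Cb$. In the Roth case, $\sigma>1$ is arbitrary and $a\lesssim b$ means $a\le C_\delta\max(1,\varepsilon^{-\delta})\,b$ for every $\delta>0$. We write $a\approx b$ if $a\lesssim b\lesssim a$. The position operator is $X$, and $P_{\le a}$, $P_{>a}$ are coordinate projections.

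An *$(E,r)$-quasimode* in an interval $\Lambda\subset\mathbb Z$ is a real vector $\phi\ne0$ such that $\phi$ and $H_\omega\phi$ are supported in $\Lambda$ and $\|(H_\omega-E)\phi\|\le r\|\phi\|$.

**Lemma 4.** *Suppose $\nu(B(E,r))>0$. For every $\omega$, every interval of length $\ell=\lceil C\nu(B(E,r))^{-\sigma}\rceil$ carries an $(E,r)$-quasimode.*

*Proof.* Let $N_n(\omega)$ count the eigenvalues in $B(E,r)$ of the restriction of $H_\omega$ to $[1,n]$. If $N_n\ge3$, some nonzero real combination of the corresponding eigenvectors vanishes at $1$ and $n$. It is a quasimode.

Cutting a bond is a rank two perturbation. Cutting a long interval into blocks of length $n$ therefore gives $\mathbb EN_n\ge n\nu(B(E,r))-2$. Take $n=\lceil13/\nu(B(E,r))\rceil$, so that $\mathbb EN_n\ge11$.

In the linearly repetitive case some word has $N_n\ge3$, and it occurs in every interval of length $Cn$.

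In the almost Mathieu case, $N_n(\theta)$ can change only at zeros of $\det(H_\theta|_{[1,n]}-E\pm r)$. These are two nonzero trigonometric polynomials of degree $n$. The eigenvalues are simple, so $N_n$ has total variation at most $8n$. Let $q$ be the least continued fraction denominator of $\alpha$ with $q\ge n$. Then $q\le Cn^\sigma$. The Denjoy–Koksma inequality gives, for every $\theta$,
$$\frac1q\sum_{j=0}^{q-1}N_n(\theta+j\alpha)\ge11-\frac{8n}q\ge3 .$$
So every interval of length $q+n$ carries a quasimode. ∎

For a formal solution of $H_\omega u=zu$, define the flux
$$F_n=-\varepsilon^{-1}\operatorname{Im}\big(u(n+1)\overline{u(n)}\big).$$
It satisfies $F_{n-1}-F_n=|u(n)|^2$. For the Weyl solution, which is square summable at $+\infty$, this gives $F_n=\sum_{k>n}|u(k)|^2$.

**Lemma 5.** *Suppose $(a,b]$ carries an $(E,r)$-quasimode with $r\ge\varepsilon$. Then every solution with $F_b>0$ satisfies $F_a\ge(1+\frac{\varepsilon}{2r})F_b$.*

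*Proof.* Let $W_n(f,g)=f(n+1)g(n)-f(n)g(n+1)$. Summation by parts gives
$$W_n(\phi,u)=\sum_{k\le n}u(k)\,((H_\omega-z)\phi)(k),$$
so $|W_n(\phi,u)|\le2r\|\phi\|(F_a-F_b)^{1/2}$. We also have the identity
$$\phi(n)W_n(u,\bar u)=u(n)W_n(\phi,\bar u)-\overline{u(n)}\,W_n(\phi,u).$$
For $n\in(a,b]$ we have $|W_n(u,\bar u)|=2\varepsilon F_n\ge2\varepsilon F_b$. Since $\phi$ is real, it follows that
$$\varepsilon F_b|\phi(n)|\le2r\|\phi\|(F_a-F_b)^{1/2}|u(n)|.$$
Taking $\ell^2$ norms over $(a,b]$ gives $\varepsilon F_b\le2r(F_a-F_b)$. ∎

**Proposition 6.** *For near $z$ there is a length $L=L(z)\ge1$ with $L\lesssim1/\mu$ such that, for every $\omega$,*
$$\|e^{|X|/4L}A\delta_0\|\le C\|A\delta_0\|,\qquad\|e^{sX}Ae^{-sX}\|\le C\quad\text{for }|\operatorname{Re}s|\le\frac1{4L}.\tag{3}$$
*Moreover $|A(n,0)|\le Ce^{-|n|/2L}$ and $m_p\le CL^p\kappa$.*

*Proof.* Choose $r\ge\varepsilon$ with $(\varepsilon/r)\nu(B(E,r))\ge\mu/2$. By Lemmas 4 and 5, the Weyl solution satisfies
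$$F_{a+n}\le\Big(1+\frac{\varepsilon}{2r}\Big)^{-\lfloor n/\ell\rfloor}F_a\le2e^{-n/L}F_a,\qquad L=C_\sigma\mu^{-\sigma},$$
where $C_\sigma\ge1$. In the Roth case take the infimum of these lengths over $\sigma>1$. Since $\mu\ge c\min(1,\varepsilon)$, we have $L\lesssim1/\mu$.

If $f$ is supported in $(-\infty,a]$, then $Af$ is a multiple of the Weyl solution on $[a,\infty)$. Hence
$$\|P_{>a+n}Af\|^2\le2e^{-n/L}\|Af\|^2.$$
The reflected statement also holds. Taking $f=\delta_0$ proves every assertion except the second bound in (3).

For that bound, split $\mathbb Z$ into blocks of length $\lceil L\rceil$. The $(i,j)$ block of $A$ has norm at most $Ce^{-|i-j|\lceil L\rceil/2L}$. The corresponding block of $e^{sX}Ae^{-sX}$ thus has norm at most $Ce^{-|i-j|/4}$, and Schur's test applies. ∎

## 3. Reduction of Theorem 2 to one inequality

In §§4 and 5 we prove, in each case of Theorem 2, that
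$$\kappa(z)\,m_2(z)\gtrsim1\qquad\text{for all near }z.\tag{U}$$

**Proposition 7.** *Assume (U). Then for near $z$, and for $x\in\Sigma$,*
$$L\approx\frac1\kappa,\qquad m_p\approx\kappa^{1-p},\qquad\kappa(x+i\varepsilon)\approx\nu(B(x,\varepsilon))\approx\nu(B(x,2\varepsilon)).\tag{4}$$
*Furthermore, $\overline M_p(1/\varepsilon)\approx Z_p(\varepsilon)$ for $\varepsilon\le1$.*

*Proof.* From $1\lesssim\kappa m_2\le CL^2\kappa^2$ and $L\lesssim1/\mu\le3/\kappa$ we get $L\approx1/\kappa\approx1/\mu$. Hence $m_p\lesssim\kappa^{1-p}$ for all $p\ge0$. The reverse bound holds at $p=2$. It extends to every $p$ by log-convexity of $p\mapsto m_p$, applied to the exponents $0,2,p$ if $p>2$ and to $p,2,4$ if $p<2$.

Now apply (2) at $x+i\varepsilon/R$. Since $\mu\lesssim\kappa$, we can choose $1\le R\lesssim1$ so that the last term is at most half the left side. Then
$$\tfrac15\nu(B(x,2\varepsilon))\le\kappa(x+i\varepsilon)\le R^2\kappa(x+i\varepsilon/R)\le2R^2\nu(B(x,\varepsilon)).$$
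This proves (4).

*Lower bound.* If $x\in\Sigma\cap B(E,\varepsilon)$, then $\kappa(z)\asymp\kappa(x+i\varepsilon)$. So (4) gives
$$m_p(z)\gtrsim\int_{B(E,\varepsilon)}\nu(B(x,\varepsilon))^{-p}\,d\nu(x).$$
When $z$ is not near, the right side vanishes. Integrate over $E$ and use (1).

*Upper bound.* Let $z$ be arbitrary, and let $x_0\in\Sigma$ be a closest point to it. Put $d=|z-x_0|\ge\varepsilon$, $z_0=x_0+id$ and $L_0=L(z_0)$. Let $G$ and $G_0$ be the resolvents at $z$ and $z_0$. With $Q=1-(z-z_0)G_0$ we have
$$G=Q^{-1}G_0,\qquad\|Q^{-1}\|=\|1+(z-z_0)G\|\le3.$$
Set $Q_s=e^{sX}Qe^{-sX}$. By (3) and Cauchy's estimate, $\|Q_s-Q\|\le1/6$ for complex $|s|\le c/L_0$. Hence $\|Q_s^{-1}\|\le6$ on this disc.

The identity $e^{sX}G\delta_0=Q_s^{-1}e^{sX}G_0\delta_0$ holds for imaginary $s$, and so throughout the disc by analyticity of each entry. By (3), $\|e^{sX}G\delta_0\|\le C\|G_0\delta_0\|$. Together with (4), this gives
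$$m_p(z)\le C\frac{\varepsilon^2}{d^2}L_0^p\,\kappa(z_0)\lesssim\frac{\varepsilon^2}{d^2}\,\frac{\nu(B(x_0,d))}{\nu(B(x_0,2d))^p}\le4\int\frac{\varepsilon^2}{|x-z|^2}\,\nu(B(x,\varepsilon))^{-p}\,d\nu(x).$$
The last step uses that $B(x,\varepsilon)\subset B(x_0,2d)$ and $|x-z|\le2d$ for $x\in B(x_0,d)$. Integrate over $E$ and use (1). ∎

For $\varepsilon$ bounded away from zero, (U) is immediate from $m_2\ge\kappa\ge c$.

## 4. Linearly repetitive potentials

### Proof of (U)

Let $\gamma(z)=\int\log|x-z|\,d\nu(x)\ge0$ be the Lyapunov exponent. It vanishes on $\Sigma$ [Le], so it is the Green function of $\mathbb C\setminus\Sigma$.

A uniformly perfect set satisfies the capacity density condition [Po], which gives uniform Hölder decay of harmonic functions at the boundary [An]. Thus, for $x_0\in\Sigma$, small $r$ and $0<\eta<1/2$,
$$\max_{|w-x_0|\le\eta r}\gamma(w)\le C\eta^c\max_{|w-x_0|\le r/2}\gamma(w).$$
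Let $\bar\gamma(r)$ be the mean of $\gamma$ on the circle $|w-x_0|=r$. By subharmonicity, the maximum on the right is at most $3\bar\gamma(r)$. So $\bar\gamma(\eta r)\le\bar\gamma(r)/2$ for a fixed small $\eta$. Jensen's formula now gives
$$\bar\gamma(r)\le2\int_{\eta r}^r\nu(B(x_0,s))\,\frac{ds}s\le C\nu(B(x_0,r)).$$
Taking $r=3\varepsilon$ and $|x_0-E|\le\varepsilon$, we obtain $\gamma(z)\le C\nu(B(E,4\varepsilon))$ for near $z$ with $\varepsilon$ small.

Let $\ell$ be the length in Lemma 4 for $r=4\varepsilon$. Since $\nu(B(E,4\varepsilon))\le17\kappa$, we have
$$\ell\ge c/\kappa,\qquad\ell\,\gamma(z)\le C.\tag{5}$$
We claim that $S(\omega)=\log(F_0/F_\ell)$, computed for the Weyl solution, is bounded uniformly in $\omega$ and $z$.

For any solution, the ratios $w_n=-u(n+1)/u(n)$ obey $w_{n-1}=(v_\omega(n)-z-w_n)^{-1}$. So $\Psi_{a,b}:w_b\mapsto w_a$ is a Möbius self-map of the upper half-plane, determined by the potential on $(a,b]$. Its derivative is $(u(b)/u(a))^2$, and $\varepsilon F_n=|u(n)|^2\operatorname{Im}w_n$. Its hyperbolic derivative is therefore
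$$\frac{|\Psi_{a,b}'(w_b)|\operatorname{Im}w_b}{\operatorname{Im}w_a}=\frac{F_b}{F_a}.$$
We use two elementary facts about a Möbius self-map $\Psi$.

* If its hyperbolic derivative is everywhere at most $8/9$, its image has hyperbolic diameter bounded by an absolute constant. Indeed, the image cannot touch the boundary, since the derivative would then have supremum $1$. So, up to isometries, $\Psi$ is the map $\zeta\mapsto k\zeta$ of the unit disc, with $k\le8/9$.
* The logarithm of its hyperbolic derivative is $4$-Lipschitz in the hyperbolic metric. Indeed, $\log\operatorname{Im}w$ and $\log\operatorname{Im}\Psi(w)$ are $1$-Lipschitz, and $|\Psi''/\Psi'|\le2/\operatorname{Im}w$.

By Lemma 5 the first fact applies to $\Psi_{\ell,2\ell}$. Apply the second to $\Psi_{0,\ell}$. It follows that the word $v_\omega|_{(0,2\ell]}$ determines $S(\omega)$ up to a bounded error.

This word occurs in every interval of length $C\ell$ of every potential in the subshift. Along the Weyl solution $F_n$ is decreasing, and $-n^{-1}\log F_n\to2\gamma(z)$ almost surely. Hence $2\gamma(z)\ge(S(\omega)-C)/(C\ell)$. By (5), $S(\omega)\le C$, as claimed.

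By translation, $F_{\ell-1}\ge cF_{-1}$. Together with the reflected estimate, this gives
$$\sum_{|n|\ge\ell}|A(n,0)|^2\ge c\|A\delta_0\|^2.$$
So $m_2\ge c\ell^2\kappa\ge c/\kappa$. ∎

### Proof of Theorem 3

For every $\lambda>0$, the spectrum is a dynamically defined Cantor set, obtained as a transversal section of the stable lamination of the trace map [DGY, Theorems 1.1 and 1.5]. In particular it is uniformly perfect, so Theorem 2 applies. Given this transversality, $\nu$ is the projection along stable leaves of the normalized measure of maximal entropy on a Markov rectangle [DG, Claim 3.2]. The entropy is $\mathcal P(0)=\log\varphi$ [DGY].

By bounded distortion and the Gibbs property, a cylinder $\Gamma\subset\Sigma$ of generation $k$ and diameter $|\Gamma|$ has $\nu(\Gamma)\asymp\varphi^{-k}$. Its distance from $\Sigma\setminus\Gamma$ is at least $c|\Gamma|$. If $\mathcal P(s)=(1-p)\log\varphi$, the Gibbs measure with parameter $s$ gives $\Gamma$ a mass comparable to
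$$|\Gamma|^se^{-k\mathcal P(s)}\asymp|\Gamma|^s\nu(\Gamma)^{1-p}.$$
Partition $\Sigma$ into cylinders with $|\Gamma|\asymp\varepsilon$. The doubling property in (4) gives $\nu(B(x,\varepsilon))\asymp\nu(\Gamma)$ for $x\in\Gamma$. Therefore
$$Z_p(\varepsilon)\asymp\sum_\Gamma\nu(\Gamma)^{1-p}\asymp\varepsilon^{-s}.$$
This proves the first assertion, with $\beta(p)=s(p)/p$.

The function $\mathcal P$ is analytic and convex, with $\mathcal P'<0$. By [DGY, Theorem 1.6],
$$\mathcal P'(0)=-\frac{\log\varphi}{\dim_H\nu},\qquad\mathcal P(\dim_H\Sigma)=0,\qquad\lim_{s\to\infty}\frac{\mathcal P(s)}s=-\frac{\log\varphi}{\tilde\alpha_u}.$$
These identities give the three stated values of $\beta$. Since $\dim_H\nu<\dim_H\Sigma$ [DGY, Theorem 1.8], $\mathcal P$ is not affine, so it is strictly convex. Thus $s(p)$ is analytic and strictly convex with $s(0)=0$, and $s(p)/p$ is strictly increasing. ∎

## 5. Self-duality

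From now on $H_\theta$ is the critical almost Mathieu operator.

Let $\mathcal A$ be the $C^*$-algebra generated by unitaries with $UV=e^{2\pi i\alpha}VU$. It is simple, so its representations are isometric, and it has a unique tracial state $\tau$. An element $Y\in\mathcal A$ has a Fourier series $\sum_{x\in\mathbb Z^2}\hat Y(x)V^{x_2}U^{x_1}$, and
$$\|Y\|_2^2:=\tau(Y^*Y)=\sum_x|\hat Y(x)|^2.$$
Put $h=U+U^*+V+V^*$. Left multiplication by $h$ on $L^2(\tau)\cong\ell^2(\mathbb Z^2)$ is the Hofstadter Hamiltonian.

Define $\pi_\theta$ by $(\pi_\theta(U)\psi)(n)=\psi(n+1)$ and $\pi_\theta(V)=e^{2\pi i(\theta+\alpha X)}$. Then $\pi_\theta(h)=H_\theta$ and
$$\pi_\theta(Y)(m,m+n)=\sum_{j}\hat Y(n,j)\,e^{2\pi ij(\theta+m\alpha)}.\tag{6}$$
Hence $\mathbb E|\pi_\theta(Y)(0,n)|^2=\sum_{x_1=n}|\hat Y(x)|^2$.

The duality automorphism $U\mapsto V$, $V\mapsto U^*$ fixes $h$. So if $Y$ is a function of $h$, then $|\hat Y|$ is invariant under rotation by $\pi/2$. For $Y=e^{-ith}$ this gives
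$$\sum_x|x|^2|\hat Y(x)|^2=2(M_2(t)-1),$$
which is the two-dimensional interpretation of Theorem 1. From now on $A$ also denotes $\varepsilon(h-z)^{-1}\in\mathcal A$.

### Proof of (U)

We first show that if $\hat Y$ is supported in $|x|_\infty\le R$, where $R\ge1$, then
$$\|Y\|\le CR^{\sigma/2}\|Y\|_2.\tag{7}$$
The large sieve [Mo] states that
$$\sum_j|f(\theta_j)|^2\le(2R+1+\delta^{-1})\int_0^1|f|^2$$
for a trigonometric polynomial $f$ of degree at most $R$ and $\delta$-separated points $\theta_j\in\mathbb R/\mathbb Z$. Any $\lceil R\rceil$ consecutive points $\theta+m\alpha$ are $cR^{-\sigma}$-separated. By (6), any $\lceil R\rceil$ consecutive rows of $\pi_\theta(Y)$ therefore have squared Hilbert–Schmidt norm at most $CR^\sigma\|Y\|_2^2$. Since $\pi_\theta(Y)$ is block tridiagonal with blocks of this size, (7) follows.

Take $\sigma<2$. Split the Fourier series of $A$ into the part $|x|_\infty\le R$ and dyadic shells outside it. By rotation invariance, $\sum|x|^2|\hat A(x)|^2\le2m_2$. Applying (7) to each piece gives
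$$\|A\|\le CR^{\sigma/2}\kappa^{1/2}+C\sum_{j\ge0}(2^jR)^{\sigma/2-1}m_2^{1/2}.$$
Choose $R^2=m_2/\kappa$. Since $\|A\|^2\ge1/2$, we get
$$\kappa m_2\ge c\,(m_2/\kappa)^{1-\sigma}.$$
For $\sigma=1$ this is (U). In the Roth case (U) follows because $m_2/\kappa\le CL^2\lesssim\max(1,\varepsilon^{-2})$. This completes the proof of Theorem 2. ∎

### Complex phases

For near $z$, put $A_k=\sum_x\hat A(x)e^{ik\cdot x}V^{x_2}U^{x_1}$. Proposition 6 and duality give $|\hat A(x)|\le Ce^{-|x|_\infty/2L}$. So $A_k$ is analytic for $|\operatorname{Im}k|_1<1/(2L)$.

Real shifts of $k$ act by automorphisms. Thus $\|A_k\|$ depends only on $\operatorname{Im}k$, and it is log-convex by the three lines theorem. Also $\pi_\theta(A_{(k_1,0)})=e^{-ik_1X}\pi_\theta(A)e^{ik_1X}$. So (3) bounds $\|A_k\|$ on one coordinate axis, and duality bounds it on the other. By convexity,
$$\|A_k\|\le C\qquad\text{for }|\operatorname{Im}k|_1\le\frac1{4L}.\tag{8}$$

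## 6. A local sum rule

The chiral gauge [BJK] is the representation
$$(\tilde\pi_\theta(U)\psi)(n)=\xi_n\psi(n+1),\qquad(\tilde\pi_\theta(V)\psi)(n)=\bar\xi_n\psi(n+1),\qquad\xi_n=ie^{-i\pi(\theta+n\alpha)}.$$
The operator $J_\theta=\tilde\pi_\theta(h)$ is the Jacobi matrix
$$(J_\theta\psi)(n)=a_n\psi(n+1)+a_{n-1}\psi(n-1),\qquad a_n=2\sin\pi(\theta+n\alpha).$$
Replacing $\theta$ by $\theta+\alpha$ translates $J_\theta$. Replacing it by $\theta+1$ conjugates $J_\theta$ by $(-1)^X$.

The monomial $V^{x_2}U^{x_1}$ becomes a shift by $x_1+x_2$, with unimodular weights proportional to $e^{i\pi\theta(x_2-x_1)}$. Hence
$$\int_0^1|\tilde\pi_\theta(Y)(m,m+n)|^2\,d\theta=\sum_{x_1+x_2=n}|\hat Y(x)|^2.\tag{9}$$

At $\theta=0$ we have $a_0=0$ and $a_{-n}=-a_n$. So $J_0$ splits into two half-line matrices, which are equivalent by a signed reflection. The vectors $\delta_0$ and $\delta_1$ thus have the same spectral measure $\rho$, a probability measure on $\Sigma$. Let $\Phi(z)=\int(x-z)^{-1}d\rho(x)$.

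**Proposition 8.** *Let $z$ be near, with $\varepsilon\le1$. Then $\operatorname{Im}\Phi(z)\le CL(z)$. If $\alpha$ is of bounded type, then $\operatorname{Im}\Phi(z)\asymp L(z)$.*

*Proof.* Let $y=1/(16\pi L)$. By (8), the function $\tilde A_\theta=\tilde\pi_0(A_{(-\pi\theta,\pi\theta)})$ is analytic and bounded by $C$ on $|\operatorname{Im}\theta|\le2y$. By continuation from real $\theta$, it equals $\varepsilon(J_\theta-z)^{-1}$ and is a symmetric matrix. For $n\ge0$ put
$$g_n(\theta)=P_{\le0}\,\tilde A_\theta\,P_{>n}.$$
We have $g_0(0)=0$. Differentiating the resolvent gives
$$g_0'(0)=-2\pi\varepsilon\,\big((J_0-z)^{-1}\delta_0\big)\big((J_0-z)^{-1}\delta_1\big)^{\top},\qquad\|g_0'(0)\|=2\pi\operatorname{Im}\Phi(z).\tag{10}$$
Cauchy's estimate proves the upper bound.

Now let $\alpha$ be of bounded type. Since $\nu$ has no atoms, $L\asymp1/\kappa$ tends to infinity uniformly as $\varepsilon\to0$. For $\varepsilon$ bounded below, both $L$ and $\operatorname{Im}\Phi$ are comparable to $1$. We may therefore assume that $L$ is large.

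The idea is that a small derivative in (10) would give $g_n$ almost double zeros at $n+1$ points. We show that $\log\|g_n\|$ has too little Riesz mass for this.

For real $\theta\notin\mathbb Z+\alpha\mathbb Z$, the entry $\tilde A_\theta(i,j)$ with $i\le j$ is the product of a left Weyl solution at $i$ and a right Weyl solution at $j$. By analyticity, $g_n(\theta)$ has rank at most one throughout the strip. Its operator and Hilbert–Schmidt norms therefore agree.

The functions $f_n=\log\|g_n\|$ are subharmonic, $1$-periodic, not identically $-\infty$, and bounded above by $C$. They are nonincreasing in $n$. Let $\mathcal C$ be the cylinder $\{|\operatorname{Im}\theta|\le y\}/\mathbb Z$.

**Step 1: a lower bound at one phase.** By (4), $m_0\asymp L^{-1}$, $m_2\asymp L$ and $m_4\asymp L^3$. The Paley–Zygmund inequality gives $\sum_{|x_1|\ge c_0L}|\hat A(x)|^2\ge c/L$ for some $c_0>0$. By rotation invariance, the same bound with a smaller $c$ holds for the sum over $x_1+x_2\ge c_0L$. Put $n_0=\lfloor c_0L/4\rfloor$. By (9),
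$$\int_0^1\|g_{2n_0}\|^2\,d\theta=\sum_x(x_1+x_2-2n_0)_+\,|\hat A(x)|^2\ge c .$$
So $f_{2n_0}\ge-C$ at some real phase.

**Step 2: integral bounds.** By a *square* we mean a set $[a-y,a+y]+i[-y,y]$ with $a\in\mathbb R$. We prove two statements.

* (i) The Riesz measure $\frac1{2\pi}\Delta f_0$ has mass at most $C_1L$ in $\mathcal C$.
* (ii) If $n_0\le n\le KL$, the mean of $|f_n|$ over every square is at most $C_K$.

We use a standard compactness fact [Hö, Theorem 4.1.9]. Consider the subharmonic functions on a fixed domain that are bounded above by $M$ and are at least $-M$ somewhere in a fixed compact subset. They form a bounded set in $L^1_{\rm loc}$. In particular, their Riesz masses are locally uniformly bounded.

Suppose that $n\ge n_0$ and $f_{2n}(\theta_*)\ge-M$ for some $\theta_*\in\mathcal C$. For $0\le j\le n$, the matrix $g_{2n}(\theta_*)$ is a submatrix of a translate of $g_n(\theta_*+j\alpha)$. Thus $f_0\ge f_n\ge-M$ at all the points $\theta_*+j\alpha$. Their real parts are $C/L$-dense, because $\alpha$ is of bounded type. Rescale by $L$ and apply the compactness fact. In every square, both the mean of $|f_n|$ and the Riesz mass of $f_0$ are then at most $C(M)$.

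By Step 1 this applies to $n=n_0$. It proves (i), and it shows that $I_{n_0}\ge-C$, where $I_n$ is the mean of $f_n$ over $\mathcal C$.

Since $P_{\le n}\tilde A_\theta P_{>n}$ has rank at most one,
$$f_{n+1}(\theta)+f_0(\theta+n\alpha)=f_n(\theta)+f_1(\theta+n\alpha).$$
So $I_n$ is an affine function of $n$. As $I_0\le C$, we get $I_{2n}\ge-C_K$ for $n_0\le n\le KL$. Hence $f_{2n}\ge-C_K$ somewhere in $\mathcal C$, and the argument above proves (ii).

**Step 3: the zeros of $g_n$.** For $0\le j\le n$, the matrix $g_n(\theta)$ is a submatrix of a translate of $g_0(\theta+j\alpha)$. By (10),
$$g_n(-j\alpha)=0,\qquad0<\|g_n'(-j\alpha)\|\le2\pi\operatorname{Im}\Phi(z).\tag{11}$$
The derivative is nonzero because half-line Weyl solutions at nonreal energy do not vanish at any site.

There are no other zeros modulo $1$. Suppose that $g_n(\theta)=0$ while $a_0\cdots a_n\ne0$. For $k>n$, the column $\tilde A_\theta\delta_k$ vanishes on $(-\infty,0]$ and solves the homogeneous equation at the sites $0,\dots,n$. It therefore vanishes on $(-\infty,n+1]$. Thus $\tilde A_\theta(m,k)=0$ whenever $m\le n+1\le k$. By symmetry $\tilde A_\theta\delta_{n+1}=0$, which contradicts invertibility.

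**Step 4: the remaining Riesz mass does not depend on $n$.** Near any point, a nonzero analytic Hilbert-space-valued function is a power of $\theta-\theta_0$ times a nonvanishing one. So the Riesz measure of $f_n$ consists of atoms at the zeros of $g_n$ and a smooth nonnegative part $\eta_n$.

Put $u_-(\theta)=P_{\le0}\tilde A_\theta\delta_0$ and $u_+(\theta)=P_{>0}\tilde A_\theta\delta_1$. The product form of the entries gives, for $i\le0$ and $j>n$,
$$\tilde A_\theta(i,j)=\frac{\tilde A_\theta(0,n+1)}{\tilde A_\theta(0,0)\,\tilde A_\theta(n+1,n+1)}\;\tilde A_\theta(i,0)\,\tilde A_\theta(n+1,j).$$
This is an identity of meromorphic functions on the strip. The logarithm of the modulus of the scalar quotient is harmonic off a discrete set. So, off a discrete set,
$$\Delta f_n(\theta)=(\Delta\log\|u_-\|)(\theta)+(\Delta\log\|u_+\|)(\theta+n\alpha).$$
Both terms are nonnegative and $1$-periodic. Integrating over $\mathcal C$ and using (i), we obtain
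$$\eta_n(\mathcal C)=\eta_0(\mathcal C)\le C_1L\qquad\text{for every }n.$$

**Step 5: conclusion.** Fix $n=\max(n_0,\lceil2C_1L\rceil)$. Since $\alpha$ is of bounded type, there is a radius $r\le y$ with $r\asymp1/L$ such that the closed discs of radius $r$ about the points $-j\alpha$, $0\le j\le n$, are disjoint in $\mathcal C$. By Step 4, one of them has $\eta_n$-mass at most $1/2$. For this $j$ put
$$\psi(\zeta)=\zeta^{-1}g_n(-j\alpha+r\zeta),\qquad|\zeta|\le1.$$
By Step 3, $\psi$ is analytic and has no zeros. So $\log\|\psi\|$ has Riesz mass at most $1/2$. The maximum principle gives $\|\psi\|\le C$. The mean of $\log\|\psi\|$ on the unit circle is at least the mean of $f_n$ on the disc, which is at least $-C$ by (ii).

Let $b=\|\psi(0)\|$, and suppose $b<1$. Schwarz's lemma gives $\|\psi(\zeta)\|\le Cb$ on $|\zeta|=b$. Jensen's formula between the radii $b$ and $1$ yields
$$-C\le\log(Cb)+\tfrac12\log(1/b).$$
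Hence $b\ge c$ in all cases. By (11), $b\le2\pi r\operatorname{Im}\Phi(z)$. Therefore $\operatorname{Im}\Phi(z)\ge cL$. ∎

## 7. Proof of Theorem 1

### Time averages

Let $\varepsilon=1/T\le1$, and let $\{x_j\}$ be a maximal $\varepsilon$-separated subset of $\Sigma$. By Proposition 7,
$$\overline M_2(T)\approx Z_2(\varepsilon)\approx\sum_j\frac1{\nu(B(x_j,\varepsilon))}\approx\sum_jL(x_j+i\varepsilon).$$
On the other hand,
$$\sum_j\operatorname{Im}\Phi(x_j+i\varepsilon)=\int_\Sigma\sum_j\frac{\varepsilon}{(x-x_j)^2+\varepsilon^2}\,d\rho(x)\asymp T,$$
because the integrand is comparable to $1/\varepsilon$ at every $x\in\Sigma$. Proposition 8 now gives
$$\overline M_2(T)\asymp T\quad\text{(bounded type)},\qquad\overline M_2(T)\ge T^{1-o(1)}\quad\text{(Roth type)}.\tag{12}$$

### The upper bound for Roth frequencies

Let $w_n=\int_0^1|e^{-itJ_\theta}(0,n)|^2d\theta$. By (9) and rotation invariance, $M_2(t)=1+\sum_{n\ge1}n^2w_n$.

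The commutator $[P_{\le0},J_\theta]$ has trace norm $2|a_0|$. By Duhamel's formula, the contraction $P_{\le0}e^{-itJ_\theta}P_{>0}$ has trace norm at most $2t|a_0|$. This also bounds its squared Hilbert–Schmidt norm, so
$$\sum_{n\ge1}\sum_{j=0}^{n-1}|e^{-itJ_{\theta-j\alpha}}(0,n)|^2\le4t\,|\sin\pi\theta|.$$
Let $q_k$ be a continued fraction denominator of $\alpha$, and integrate over the arc $\operatorname{dist}(\theta,\mathbb Z)\le2/q_k$. Every orbit segment of length $q_k$ meets this arc. Therefore
$$\sum_{n\ge1}\lfloor n/q_k\rfloor\,w_n\le\frac{Ct}{q_k^2},\qquad\text{and so}\qquad\sum_{q_k\le n<q_{k+1}}n^2w_n\le Ct\,\frac{q_{k+1}}{q_k}\le Ct\,q_k^{\sigma-1}.$$
Since $\|J_\theta\|\le4$, the exponential series shows that the terms with $n>20t$ contribute $O(1)$. There are $O(\log(2+t))$ denominators $q_k\le20t$. Hence $M_2(t)\le Ct^\sigma\log(2+t)$ for $t\ge1$ and every $\sigma>1$. With (12), this also gives $\overline M_2(T)=T^{1+o(1)}$.

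### Removing the time average

Let $\partial$ be the derivation of $\mathcal A$ that multiplies $\hat Y(x)$ by $ix_1$. Then $M_2(t)=1+\|\partial e^{-ith}\|_2^2$. Let $\chi$ be the spectral measure of the vector $\partial h$ for the self-adjoint operator $[h,\cdot]$ on $L^2(\tau)$. Duhamel's formula gives
$$M_2(t)=1+\int\frac{4\sin^2(\xi t/2)}{\xi^2}\,d\chi(\xi),\qquad\overline M_2(T)=1+\int\frac{2\,d\chi(\xi)}{4T^{-2}+\xi^2}.$$
Comparing the integrands gives $M_2(t)\le4\overline M_2(t)$. Comparing them separately on $|\xi|\le1/t$ and $|\xi|>1/t$ gives, for $K\ge1$,
$$\overline M_2(Kt)\le K^2M_2(t)+5\overline M_2(t).$$
For bounded type, take $K$ to be a large constant. Then (12) yields $M_2(t)\asymp t$. For Roth type, take $K=t^\delta$. This yields $M_2(t)\ge t^{1-\delta-o(1)}$ for every $\delta>0$, and so $M_2(t)=t^{1+o(1)}$. ∎
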